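\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prob}[thm]{Problem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tmf}{\mathit{tmf}}
\newcommand{\ko}{\mathit{ko}}
\newcommand{\BPn}[1]{BP\langle #1\rangle}
\newcommand{\mm}{/\!/}
\newcommand{\pow}[1]{[\![#1]\!]}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\Spec}{Spec}

\title{Power operations and $E_\infty$ ring spectra\\ with cyclic cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The mod $2$ cohomologies of $\ko$ and $\tmf$ are cyclic modules over the Steenrod algebra. We show that these two spectra have no higher analogues with this property. A connective $E_\infty$-algebra with cyclic mod $p$ cohomology has the cohomology of the sphere, of $\BPn n$ for some $n\le 3$, or, when $p=2$, of $\ko$ or $\tmf$. One of the two steps adapts Lawson's obstruction to an $E_\infty$ structure on $BP$. It also shows that the norms $BP^{((G))}$ of the Real Brown--Peterson spectrum are not commutative.
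\end{abstract}

\section{Introduction}

Let $\mathcal A$ be the mod $p$ Steenrod algebra. At the prime $2$, the $E_\infty$-algebras $H\Z$, $\ko$ and $\tmf$ have cohomology $\mathcal A\mm\mathcal A(0)$, $\mathcal A\mm\mathcal A(1)$ and $\mathcal A\mm\mathcal A(2)$. The solution of the Hopf invariant one problem shows that $\mathcal A\mm \mathcal A(3)$ cannot be the next term, but it leaves room for a next term built on some other sub-Hopf algebra. We put the question as follows.

\begin{prob}\label{prob:main}
Which cyclic $\mathcal A$-modules are the cohomology of a connective $E_\infty$-algebra? In particular, do $\ko$ and $\tmf$ have analogues with cyclic cohomology at higher chromatic heights, or at odd primes?
\end{prob}

We will show that the answer to the second question is \emph{no}. For the first, we will show that there is nothing beyond the known examples except possibly $\BPn 2$ and $\BPn 3$.

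\subsection{Background}

If $H^*R\cong\mathcal A\mm B$, then the Adams spectral sequence for $R$-homology starts from $\Ext$ over $B$ rather than over $\mathcal A$. This is a principal reason that one can calculate with $\ko$ and $\tmf$, whose cohomology is determined in \cite{stong,mathew}. Closely related are the equivalences
\[
\ko\wedge C\eta\simeq \BPn1,\qquad \tmf\wedge D\mathcal A(1)\simeq \BPn2
\]
at the prime $2$, due to Wood and to Hopkins--Mahowald; see \cite{mathew}. They exhibit a truncated Brown--Peterson spectrum as a finite extension of a smaller commutative ring that detects more of the stable stems. One would like such a ring at every height.

Two kinds of restriction were known. First, the Hopf invariant one theorems \cite{adams,liulevicius,sy} limit the first Steenrod operation that can act nontrivially on the unit class. At $p=2$ it is one of $Sq^1$, $Sq^2$, $Sq^4$, $Sq^8$.

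Second, there are results on the family $H^*\BPn n=\mathcal A\mm E(Q_0,\dots,Q_n)$, where $\BPn{-1}=H\F_p$ and $\BPn\infty=BP$. Its members are realized by $E_\infty$-algebras for $n\le1$, and for $n=2$ at the primes $2$ and $3$ \cite{ln,hl}. Lawson \cite{lawson} showed that they are not so realized for $4\le n\le\infty$ at $p=2$, and Senger \cite{senger} proved the same at odd primes.

Lawson's secondary operation takes the class $\xi_1^2$ as input. It therefore says nothing about rings which, like $\ko$ and $\tmf$, detect $\eta$. Infinitely many candidates of that kind escape both restrictions. Among them are the modules dual to
\[
\F_2[\zeta_1^8,\zeta_2^4,\zeta_3^2,\zeta_4^2,\zeta_5,\zeta_6,\dots],\qquad
\F_2[\zeta_1^4,\zeta_2^2,\zeta_3^2,\dots],\qquad
\F_2[\zeta_1^4,\zeta_2^4,\zeta_3^4,\dots].
\]
The first would be a $\tmf$ of height three. The other two would be $2$-typical counterparts of $MSU$ and $MSp$. Our main theorem excludes all such candidates.

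\begin{thm}[\ref{thm:classification}]\label{thm:main}
Let $R$ be a connective $E_\infty$-algebra whose mod $p$ cohomology is a nonzero cyclic $\mathcal A$-module. Then $H^*R$ is isomorphic to the cohomology of one of the following:
\begin{enumerate}
\item the sphere spectrum;
\item $\BPn n$, for some $-1\le n\le 3$;
\item $\ko$ or $\tmf$, with $p=2$.
\end{enumerate}
\end{thm}

In particular, Wood's theorem has no analogue past height two.

\begin{cor}[\ref{cor:wood}]
Suppose that $R\wedge X\simeq\BPn n$ after $p$-completion, where $R$ is a connective $E_\infty$-algebra, $X$ is bounded below, and $3\le n\le\infty$. Then either $R$ is the $p$-adic sphere, or $n=3$ and $R$ itself has the cohomology of $\BPn3$.
\end{cor}

The obstruction that we use at infinite height does not need the homology of $R$ to embed in the dual Steenrod algebra. It gives the following as well.

\begin{thm}[\ref{thm:generators}]\label{thm:intro-generators}
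Let $R$ be a connective $E_\infty$-algebra such that $H_*(R;\F_2)$ is a polynomial algebra of finite type on generators of positive even degree, and such that $Sq^2$ is nonzero on $H^0R$. Then $H_*R$ has generators in infinitely many degrees that are not of the form $2(2^j-1)$.

In particular, no smash power of the $2$-primary ring spectrum $BP$ refines to an $E_\infty$-algebra, and neither does $BP^{((G))}$ for any nontrivial cyclic $2$-group $G$.
\end{thm}

\subsection{Remarks on the method}

The idea of \cite{lawson} is that a subalgebra of the dual Steenrod algebra can be closed under all Dyer--Lashof operations and still be unrealizable. The failure occurs one order further, and it can be calculated from power operations in complex bordism modulo decomposables. The calculation there, which builds on Johnson--Noel \cite{jn}, produces a coefficient that is twice an odd number. Mod $2$ homology cannot see it, but the relation $\langle2\rangle(\alpha)=0$ trades the factor $2$ for an indecomposable element of $MU_*$.

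We use the same mechanism. Our coefficient is $\binom N{N/2}$ for $N$ a power of $2$, and its factor $2$ is traded for $v_2$. There are two differences. We apply the operation to homology generators of $R$ in high degrees, rather than to a class of $MU_*$ in low degree, and so the calculation is insensitive to replacing the generators by their $2^e$-th powers. Also, instead of constructing a secondary operation from an Adem relation, we test the lift of that relation to $MU$-homology. For this we view the Adem relations as the symmetry of a series in two variables, as in \cite{bm,bmms}.

Candidates of finite height are excluded differently. We follow the idea of Hopkins and Mahowald, explained in \cite{mathew}, of attaching to a ring spectrum a stack over the moduli of formal groups. The appearance of cyclic and quaternion groups is familiar from the classification of finite subgroups of the Morava stabilizer groups \cite{hewett}, though we only need an elementary fact about them.

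\subsection{Further questions}

We do not address which of $\BPn2$ (for $p\ge5$) and $\BPn3$ occur in Theorem~\ref{thm:main}; these are questions raised in \cite{senger}. Our theorem also classifies only cohomology modules, which leaves the following.

\begin{prob}
Is every $2$-complete connective $E_\infty$-algebra with cohomology $\mathcal A\mm\mathcal A(2)$ equivalent to the completion of $\tmf$?
\end{prob}

\subsection{Outline of proof}

In Section~\ref{sec:sub} we use Steinberger's calculations to restrict the possible homology of $R$. At odd primes only the sphere and the Brown--Peterson family remain. At $p=2$ the homology is described by a nonincreasing sequence of exponents, its \emph{profile}.

Section~\ref{sec:power} shows that a certain composite of two Dyer--Lashof operations must vanish on indecomposables if there are too few generators in the intermediate degrees. This excludes the profiles, other than that of the sphere, that never reach zero.

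In Section~\ref{sec:finite} we treat a profile that reaches zero. If it is not of Brown--Peterson type, then it produces a finite subgroup of the height $n$ stabilizer group that surjects onto $(\Z/2)^n$. This forces $n\le2$. Section~\ref{sec:app} assembles the results.

\subsection{Terminology and framework}

All spectra and smash products are implicitly $p$-completed, which affects neither homology nor the existence of an $E_\infty$ structure on $R$. We write $H=H\F_p$, and homology has coefficients in $\F_p$. From Section~\ref{sec:power} on, $p=2$ unless we say otherwise.

The dual Steenrod algebra is $\mathcal A_*$. At $p=2$ we write $\zeta_i$ for the conjugate of $\xi_i$, so that
\[
\psi(\zeta_k)=\sum_j\zeta_j\otimes\zeta_{k-j}^{2^j}.
\]
The indecomposables of $H_*R$ are denoted $QH_*R$. An element of homological degree $2w$ is said to have \emph{weight} $w$. Thus $v_i$ has weight $2^i-1$, and the Euler class of a complex line bundle has weight $-1$.

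\section{Subalgebras of the dual Steenrod algebra}\label{sec:sub}

\subsection{Dyer--Lashof operations}

Let $R$ be a connective $E_\infty$-algebra with $H_0R=\F_p$. Postnikov truncation followed by reduction mod $p$ gives a map $R\to H$ of $E_\infty$-algebras.

\begin{defn}
We write $C(R)$ for the image of $H_*R\to\mathcal A_*$.
\end{defn}

This is a subalgebra and a left subcomodule, and it is closed under the Dyer--Lashof operations. If $H^*R$ is nonzero and cyclic, then $H_0R=\F_p$ and $H_*R\cong C(R)$.

\begin{thm}[Steinberger {\cite[III.2]{bmms}}]\label{thm:steinberger}
At $p=2$ we have $Q^{2^i}\zeta_i=\zeta_{i+1}$, and $Q^s\zeta_i=Q^{s+2^i-2}\zeta_1$ whenever $2^i$ divides $s$. At odd primes we have $Q^{p^i}\bar\xi_i=\bar\xi_{i+1}$ for $i\ge1$ and $Q^{p^i}\bar\tau_i=\bar\tau_{i+1}$ for $i\ge0$.
\end{thm}

At $p=2$ and for $k>i$, it follows that $Q^{2^k-2^i}\zeta_i=Q^{2^k-2}\zeta_1=Q^{2^{k-1}}\zeta_{k-1}=\zeta_k$. By the Cartan formula,
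\begin{equation}\label{eq:DL}
Q^{2^e(2^k-2^i)}\big(\zeta_i^{2^e}\big)=\zeta_k^{2^e}\qquad(k>i,\ e\ge0).
\end{equation}

We need two structural facts about $\mathcal A_*$.
\begin{itemize}
\item If $C\subset\mathcal A_*$ is a subalgebra and a left subcomodule, then the ideal $J$ generated by its elements of positive degree is a Hopf ideal, and $C$ is determined by $J$ \cite{masuoka}.
\item At $p=2$, every Hopf ideal has the form $(\zeta_1^{2^{e_1}},\zeta_2^{2^{e_2}},\dots)$ with $0\le e_i\le\infty$, where $\zeta^{2^\infty}$ means $0$. For all $i,j\geq1$, either $e_i\le e_{i+j}+j$ or $e_j\le e_{i+j}$ \cite{am}.
\end{itemize}
When $C=C(R)$, the Cartan formula shows that $J$ is also closed under Dyer--Lashof operations.

\subsection{Profiles}

\begin{prop}\label{prop:profile}
At $p=2$ there is a sequence $(e_1,e_2,\dots)$, the \emph{profile} of $R$, such that
\[
C(R)=\F_2[\zeta_1^{2^{e_1}},\zeta_2^{2^{e_2}},\dots]
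\qquad\text{and}\qquad e_{i+1}\le e_i\le e_{i+1}+1 .
\]
\end{prop}

\begin{proof}
Let $(e_i)$ describe the ideal $J$. If $e_i$ is finite, then applying \eqref{eq:DL} to $\zeta_i^{2^{e_i}}\in J$ gives $\zeta_{i+1}^{2^{e_i}}\in J$. Hence $e_{i+1}\le e_i$.

The condition on Hopf ideals with $j=1$ says that $e_i\le e_{i+1}+1$ or $e_1\le e_{i+1}$. The second alternative implies the first, because $e_i\le e_1$.

We now have $e_{k-j}\le e_k+j$ for $0\le j<k$, so the coproduct formula shows that $\F_2[\zeta_i^{2^{e_i}}]$ is a left subcomodule. It generates the same ideal as $C(R)$, and so it equals $C(R)$.
\end{proof}

The profile of $\BPn n$ consists of $n+1$ ones followed by zeros. The profiles of $\ko$ and $\tmf$ are $(2,1,0,\dots)$ and $(3,2,1,0,\dots)$. If $e_1=\infty$, then every $e_i$ is infinite and $C(R)=\F_2$.

\subsection{Odd primes}

\begin{prop}\label{prop:odd}
If $p$ is odd and $H^*R$ is nonzero and cyclic, then $H_*R$ is either $\F_p$ or $H_*\BPn n$ for some $-1\le n\le\infty$.
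\end{prop}

\begin{proof}
Suppose that $C=H_*R$ is not $\F_p$. An element of least positive degree in $C$ is primitive in $\mathcal A_*$, so it is a multiple of $\tau_0$ or of some $\xi_1^{p^e}$. In the second case a minimal cell structure on $R$ begins with a two-cell complex on which $P^{p^e}$ is nonzero, and therefore $e=0$ \cite{liulevicius,sy}. In the first case $C$ contains $\bar\tau_1=Q^1\bar\tau_0$, whose coproduct has the term $\bar\tau_0\otimes\bar\xi_1$.

Either way $\bar\xi_1\in C$, and Theorem~\ref{thm:steinberger} puts every $\bar\xi_i$ in $C$. Thus $\mathcal A_*/J$ is a quotient Hopf algebra of the exterior algebra on the primitives $\bar\tau_i$. So $J$ is generated by all the $\bar\xi_i$ and some of the $\bar\tau_i$. If $\bar\tau_i\in J$, then $\bar\tau_{i+1}\in J$ by Theorem~\ref{thm:steinberger}. Hence $J$ is the ideal belonging to $H_*\BPn n$ for some $n$.
\end{proof}

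\section{Power operations to first order}\label{sec:power}

\subsection{Power operations for $MU$-algebras}

Let $E$ be an $E_\infty$ $MU$-algebra with formal group law $F$, and write $[2]_F(x)=x\langle2\rangle(x)$. The Thom classes of $MU$ give operations
\[
P\colon E^{2k}(X)\to E^{4k}(X\times BC_2),
\]
natural in $X$ and in $E$. They double weight. Let $\beta$ be the Euler class of the nontrivial complex line bundle on the new factor $BC_2$.

\begin{thm}[{\cite{quillen}, \cite[VIII]{bmms}}]\label{thm:P}
The operation $P$ has the following properties.
\begin{enumerate}
\item $P(1)=1$, $P(ab)=P(a)P(b)$, and $P(a+b)=P(a)+P(b)+ab\langle2\rangle(\beta)$.
\item If $\alpha$ is the Euler class of a complex line bundle, then $P(\alpha)=\alpha(\alpha+_F\beta)$.
\item The class $P(P(a))\in E^{8k}(X\times BC_2\times BC_2)$ is invariant under interchange of the two copies of $BC_2$.
\item If $E$ is an $E_\infty$ $H$-algebra and $a\in\pi_{2w}E$, then $P(a)=\sum_{j\ge0}Q^{2w+j}(a)u^j$. Here $u$ generates $H^1BC_2$, and $\beta=u^2$.
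\end{enumerate}
\end{thm}

Suppose that $E_*$ is a connective free $MU_*$-module of finite type on even generators. Then $E$ is a product of suspensions of $MU$, and so
\[
E^*(BC_2)=E^*\pow\alpha/[2]_F(\alpha),\qquad
E^*(BC_2\times BC_2)=E^*\pow{\alpha,\beta}/([2]_F(\alpha),[2]_F(\beta)).
\]

\subsection{A test ring}

Let
\[
\Lambda=\Z[v_1,v_2]/(2,v_1,v_2)^2=\Z/4\oplus\F_2v_1\oplus\F_2v_2 .
\]
It receives a map $MU_*\to BP_*\to\Lambda$ that kills the Araki generators $v_i$ for $i\ge3$. The resulting formal group law is additive modulo $(2,v_1,v_2)$, and it has $\langle2\rangle(x)=2+v_1x+v_2x^3$.

\begin{defn}
Put $d=\alpha\beta(\alpha+\beta)$, and define
\[
D=\Lambda[\alpha,\beta,d^{-1}]/(\langle2\rangle(\alpha),\langle2\rangle(\beta)),
\qquad K=\F_2[\alpha,\beta,d^{-1}].
\]
An element of either ring is \emph{symmetric} if it is fixed by interchanging $\alpha$ and $\beta$. We write $\gamma=\alpha+_F\beta\in D$.
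\end{defn}

\begin{lem}\label{lem:D}
We have $D/2D=K$, and multiplication by $2$ induces an isomorphism $K\to2D$. In $D$,
\[
v_2\,\alpha\beta\gamma=2,\qquad v_2\beta^3=2\,\frac{\beta^3}d,\qquad v_1\beta=2+2\,\frac{\beta^3}d .
\]
\end{lem}

\begin{proof}
In $\Lambda[\alpha,\beta,d^{-1}]$ the ideal $(2,v_1,v_2)$ has square zero. The quotient by it is $K$, and it is a free $K$-module on $2$, $v_1$ and $v_2$. Both relations lie in this ideal. Solving them gives
\[
v_1=v_2(\alpha^2+\alpha\beta+\beta^2),\qquad 2=v_2d .
\]
So the image of the ideal in $D$ is free over $K$ on $v_2$, or equally on $2$. The displayed identities follow, since $\gamma\equiv\alpha+\beta$ mod $2$ and $\beta(\alpha^2+\alpha\beta+\beta^2)=d+\beta^3$ in $K$.
\end{proof}

The following calculation is the source of our obstruction.

\begin{lem}\label{lem:asymmetry}
Let $N\ge8$ be a power of $2$, and let $s_1,s_2\in\Z/4$ and $t_1,t_2\in\F_2$. If the element
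\[
T=\Big(s_1+2t_1\frac{\beta^3}d\Big)\beta^{2N}+\Big(s_2+2t_2\frac{\beta^3}d\Big)(\alpha\gamma)^N
\]
of $D$ is symmetric, then $s_1$ is even.
\end{lem}

\begin{proof}
Suppose that $s_1$ is odd. Since $\beta^{2N}\in K$ is not symmetric, $s_2$ is odd too. Write $s_j=1+2a_j$.

The element $\beta^2+\alpha\gamma$ reduces to the symmetric element $\alpha^2+\alpha\beta+\beta^2$ of $K$. As $N$ is even and $4=0$, its $N$th power is symmetric in $D$. The binomial coefficients $\binom Nj$ with $0<j<N$ are divisible by $4$, except for $\binom N{N/2}\equiv2$. Therefore
\[
(\beta^2+\alpha\gamma)^N=\beta^{2N}+(\alpha\gamma)^N+2(\beta d)^{N/2}.
\]
Subtract this from $T$ and divide by $2$, using Lemma~\ref{lem:D}. We obtain a symmetric element
\[
(\beta d)^{N/2}+\Big(a_1+t_1\frac{\beta^3}d\Big)\beta^{2N}+\Big(a_2+t_2\frac{\beta^3}d\Big)\alpha^N(\alpha+\beta)^N
\]
of $K$. Now add $a_2(\alpha^2+\alpha\beta+\beta^2)^N$ and multiply by $d$. With $a=a_1+a_2$, we find that the polynomial
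\[
f=d^{N/2+1}\beta^{N/2}+a\,d\beta^{2N}+t_1\beta^{2N+3}+t_2\,\alpha^N\beta^3(\alpha+\beta)^N
\]
is symmetric.

Apart from their coefficients, the four terms of $f$ vanish along $\alpha=0$ to the distinct orders $N/2+1$, $1$, $0$, $N$. They vanish along $\beta=0$ to the distinct orders $N+1$, $2N+1$, $2N+3$, $3$. The first term is always present. So the order of $f$ along $\alpha=0$ lies in $\{0,1,N/2+1\}$, and its order along $\beta=0$ lies in $\{3,N+1\}$. These sets are disjoint for $N\ge8$, which contradicts the symmetry of $f$.
\end{proof}

\subsection{A vanishing theorem for iterated operations}

\begin{thm}\label{thm:gap}
Let $R$ be a connective $E_\infty$-algebra such that $H_*R$ is a polynomial algebra of finite type on generators of positive even degree. Let $q\ge1$ be a power of $2$, put $w_j=q(2^j-1)$, and fix $i\ge2$. Suppose that every generator whose weight $w$ satisfies
\begin{equation}\label{eq:range}
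2w_i-1\le w\le\tfrac12(w_{i+3}+3)
\end{equation}
has weight $w_{i+1}$ or $w_{i+2}$. Then the composite
\[
Q^{2(w_{i+3}-w_{i+1})}\,Q^{2(w_{i+1}-w_i)}\colon QH_{2w_i}R\to QH_{2w_{i+3}}R
\]
is zero.
\end{thm}

\begin{proof}
\emph{Linearization.} Let $E=MU\wedge R$ and $E'=E\wedge R$, with homotopy rings $U$ and $U'$. There are maps of $E_\infty$ $MU$-algebras
\[
E\to E'\xrightarrow{\ \mu\ }E,\qquad E'\to H\wedge R .
\]
The first is the unit and $\mu$ is multiplication, so their composite is the identity. The last is induced by the truncation $E\to H$.

The Atiyah--Hirzebruch spectral sequences for $MU_*R$ and $E_*R$ collapse because they are concentrated in even degrees. Hence $U$ is polynomial over $MU_*$, and $U'$ is polynomial over $U$ on classes $z$ that lift the generators of $H_*R$. Subtracting $\mu(z)$ from $z$, we may assume that these classes lie in $I=\ker(\mu\colon U'\to U)$. They then form a basis of the $U$-module $I/I^2$.

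By naturality $P$ carries $U$ into $U\pow\alpha$ and $I$ into $I\pow\alpha$, modulo $[2]_F(\alpha)$. For each generator $y$ we can therefore write
\[
P(y)\equiv\sum_zc_{y,z}(\alpha)\,z\pmod{I^2\pow\alpha}.
\]
If $y$ and $z$ have weights $w$ and $w'$, then
\begin{equation}\label{eq:c}
c_{y,z}(\alpha)=\sum_{m\ge0}a_m\alpha^{n+m},\qquad n=w'-2w,
\end{equation}
where $a_m\in U$ has weight $m$, and $a_m=0$ if $n+m<0$. Mapping to $H\wedge R$ and using Theorem~\ref{thm:P}(4), we see that $a_0$ mod $2$ is the coefficient of $z$ in $Q^{2(w'-w)}y\in QH_*R$.

\emph{Passage to the test ring.} Extend $MU_*\to\Lambda$ to a graded ring map $U\to\Lambda$ by killing the polynomial generators. Since $\Lambda$ is zero in weights above $3$, a homogeneous power series in $\alpha,\beta$ over $U$ maps to a polynomial over $\Lambda$, and then to an element of $D$. We determine two such images of the series \eqref{eq:c}.

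First, $a_1$ maps to a multiple of $v_1$ and $a_3$ to a multiple of $v_2$, while the other $a_m$ with $m>0$ map to zero. By Lemma~\ref{lem:D},
\begin{equation}\label{eq:first}
c_{y,z}(\beta)\longmapsto\Big(s+2t\frac{\beta^3}d\Big)\beta^n
\end{equation}
for some $s\in\Z/4$ and $t\in\F_2$, with $s\equiv a_0$ mod $2$. This image is zero if $n<-3$.

Second, apply $P$ to $c_{y,z}(\alpha)$, with $\beta$ as the new variable. Modulo $\langle2\rangle(\beta)$ the operation $P$ is a ring homomorphism, and it sends $\alpha$ to $\alpha\gamma$. We may apply it term by term: a tail divisible by $\alpha^L$ is sent to a multiple of $\alpha^L$, and for large $L$ this vanishes over $\Lambda$ for degree reasons.

The coefficients of $P(a_m)$ have weight at least $2m$. So $P(a_m)$ maps to zero for $m\ge2$, and $P(a_1)$ maps to a multiple of $v_2\beta$. Also $P(a_0)$ maps to $a_0$, since a ring homomorphism $\Z_2\to D$ factors through $\Z/4$. Because $v_2\alpha\beta\gamma=2$, we get
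\begin{equation}\label{eq:second}
P(c_{y,z}(\alpha))\longmapsto s'\,(\alpha\gamma)^n
\end{equation}
for some $s'\in\Z/4$ with $s'\equiv a_0$ mod $2$. This image is zero if $n<-1$.

\emph{The Adem relation.} Fix generators $y$ of weight $w_i$ and $x$ of weight $w_{i+3}$. Reduce $P(P(y))$ modulo $I^2$, take the coefficient of $x$, and let $S$ be its image in $D$. By Theorem~\ref{thm:P}(3), $S$ is symmetric. Since $P$ preserves $I^2$ modulo $\langle2\rangle(\beta)$, the element $S$ is the image of
\[
\sum_zP(c_{y,z}(\alpha))\,c_{z,x}(\beta).
\]
By \eqref{eq:first} and \eqref{eq:second}, a generator $z$ of weight $w$ contributes only if $w-2w_i\ge-1$ and $w_{i+3}-2w\ge-3$. This is the range \eqref{eq:range}, so $w$ is $w_{i+1}$ or $w_{i+2}$.

Put $N=2^{i+1}q$, so that $N\ge 8$. The exponents that occur are
\begin{align*}
w_{i+1}-2w_i&=q,& w_{i+3}-2w_{i+1}&=2N+q,\\
w_{i+2}-2w_i&=N+q,& w_{i+3}-2w_{i+2}&=q.
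\end{align*}
Collecting the generators of each of the two weights, we find
\[
S=(\alpha\beta\gamma)^q\left[\Big(s_1+2t_1\frac{\beta^3}d\Big)\beta^{2N}+\Big(s_2+2t_2\frac{\beta^3}d\Big)(\alpha\gamma)^N\right]
\]
with $s_j\in\Z/4$ and $t_j\in\F_2$. Here $s_1$ mod $2$ is the coefficient of $x$ in
\[
Q^{2(w_{i+3}-w_{i+1})}Q^{2(w_{i+1}-w_i)}y\in QH_*R .
\]
The factor $\alpha\beta\gamma$ is a symmetric unit of $D$, so Lemma~\ref{lem:asymmetry} shows that $s_1$ is even. As $x$ and $y$ were arbitrary, the composite vanishes.
\end{proof}

\begin{cor}\label{cor:infinite}
Let $R$ be a connective $E_\infty$-algebra with cyclic mod $2$ cohomology and profile $(e_j)$. If $e_1$ is finite, then $e_j=0$ for some $j$.
\end{cor}

\begin{proof}
Otherwise $H_*R$ is polynomial on the classes $y_j=\zeta_j^{2^{e_j}}$, all of even degree, and $e_j$ is eventually equal to a constant $e\ge1$. Put $q=2^{e-1}$, so that $y_j$ has weight $w_j$ for large $j$. For large $i$, the only generators in the range \eqref{eq:range} are $y_{i+1}$ and $y_{i+2}$. By \eqref{eq:DL}, the composite in Theorem~\ref{thm:gap} sends $y_i$ to $y_{i+3}$, which is a contradiction.
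\end{proof}

For example, $\F_2[\zeta_1^4,\zeta_2^4,\dots]$ is closed under every Dyer--Lashof operation by the Cartan formula, and yet it is not realized. When $e_1=1$ the corollary recovers Lawson's theorem that $BP$ is not an $E_\infty$-algebra at the prime $2$.

\section{Finite profiles}\label{sec:finite}

In this section $R$ is a connective homotopy commutative ring spectrum whose homology, as a comodule algebra, is
\[
C=\F_2[\zeta_1^{2^{e_1}},\dots,\zeta_{n+1}^{2^{e_{n+1}}},\zeta_{n+2},\zeta_{n+3},\dots].
\]
We assume that $e_{i+1}\le e_i\le e_{i+1}+1$, that $e_{n+1}=1$, and that $e_1\ge2$. In particular $n\ge1$.

Let $\mathcal P=\F_2[\zeta_1^2,\zeta_2^2,\dots]$ and $C'=C\cap\mathcal P$. Then $\mathcal P$ is a free $C'$-module of rank
\[
r=2^{(e_1-1)+\dots+(e_n-1)} .
\]

\subsection{Brown--Peterson homology}

\begin{lem}\label{lem:BP}
We have $BP_*R=\Z_2[v_1,\dots,v_n][y_1,y_2,\dots]$, where the classes $y_i$ map to polynomial generators of $C'$ under $BP_*R\to H_*R$.
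\end{lem}

\begin{proof}
By change of rings, the $E_2$-term of the Adams spectral sequence for $BP\wedge R$ is $\Ext$ over the exterior coalgebra $\mathcal A_*\mm\mathcal P$ with coefficients in $C$. It is the cohomology of the Koszul complex $C[q_0,q_1,\dots]$, in which $q_j$ detects $v_j$ and $v_0=2$. The differential is the derivation that vanishes on $C'$ and on the $q_j$, and that is given for $k\ge n+2$ by
\[
\zeta_k\longmapsto q_{k-1}+\sum_{j=1}^{k-1}q_{j-1}\,\zeta_{k-j}^{2^j}.
\]
These elements form a regular sequence in $C'[q_0,q_1,\dots]$. Moreover $C$ is free over $C'$ on the squarefree monomials in the $\zeta_k$ with $k\ge n+2$. Hence $E_2=C'[q_0,\dots,q_n]$.

This lies in even stems, so the spectral sequence collapses. It converges because $BP\wedge R$ is complete and of finite type. Lifting the generators of $C'$ gives the result.
\end{proof}

\subsection{A stabilizer group}

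\begin{prop}\label{prop:group}
There is a formal group law of height $n$ over $\overline\F_2$ with a group $G$ of automorphisms such that $G$ has order $r$ and surjects onto $(\Z/2)^n$.
\end{prop}

\begin{proof}
Let $k=\F_2[v_n]$. The ideal $I_n=(2,v_1,\dots,v_{n-1})$ is invariant, so
\[
T=BP_*R/I_n=k[y_1,y_2,\dots]
\]
is a $BP_*BP$-comodule algebra. In other words, the groupoid of $2$-typical formal group laws and strict isomorphisms acts on $\Spec T$.

Let $x\colon T\to k$ be the $k$-algebra map that kills the $y_i$, and let $\Gamma$ be the resulting formal group law over $k$. The orbit of the point $x$ is described by the map
\[
\omega\colon T\xrightarrow{\ \psi\ }BP_*BP\otimes_{BP_*}T\xrightarrow{1\otimes x}BP_*BP\otimes_{BP_*}k=k[t_1,t_2,\dots].
\]
It is $k$-linear because $v_n$ is invariant modulo $I_n$. The stabilizer of $x$ is $\Spec\mathcal O$, where
\[
\mathcal O=k[t_1,t_2,\dots]\otimes_{T}k
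\]
is formed using $\omega$ and $x$. It is a closed subgroup scheme of the scheme of strict automorphisms of $\Gamma$.

Modulo $v_n$, the target of $\omega$ becomes $BP_*H=\mathcal P$, and $\omega$ becomes the map induced by the ring map $R\to H$. By Lemma~\ref{lem:BP} this is the inclusion $C'\subset\mathcal P$. Lift a basis of $\mathcal P$ over $C'$ to $k[t_1,t_2,\dots]$. By the graded Nakayama lemma the lifts generate this ring as a $T$-module. Both rings are free over $k$, so a comparison of Poincar\'e series shows that the lifts are a basis.

Thus $\mathcal O$ is free of rank $r$ over $k$, and $\mathcal O/v_n=\mathcal P\otimes_{C'}\F_2$. Since $e_1\ge2$, the ring $C'$ is zero in degree $2$. Therefore $t_1$ is nonzero in $\mathcal O$. Being homogeneous, it remains nonzero in $\mathcal O/(v_n-1)$.

Now set $v_n=1$ and extend scalars to $\overline\F_2$, so that $\Gamma$ has height $n$. Its automorphism scheme is an inverse limit of finite \'etale schemes \cite[6.1, A2.2]{ravenel}, so every closed subscheme is reduced. It follows that the group $G$ of $\overline\F_2$-points of $\mathcal O/(v_n-1)$ has order $r$, and that $t_1$ is a nonzero function on $G$.

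The function $t_1\colon G\to\overline\F_2$ records the coefficient of the quadratic term of a strict automorphism, so it is a homomorphism. Each $\lambda\in\F_{2^n}^\times$ acts on $\mathcal O\otimes\overline\F_2$ by multiplying elements of weight $w$ by $\lambda^w$. This action fixes $v_n$, so it permutes $G$, and it multiplies $t_1$ by $\lambda$. Hence $t_1(G)$ is a nonzero vector space over $\F_{2^n}$, and it surjects onto $(\Z/2)^n$.
\end{proof}

\begin{thm}\label{thm:finite}
Under the assumptions of this section, $(e_1,\dots,e_{n+1})$ is $(2,1)$ or $(3,2,1)$.
\end{thm}

\begin{proof}
The endomorphisms of a formal group law of finite height over $\overline\F_2$ lie in a division algebra of characteristic zero \cite[A2.2]{ravenel}. So $-1$ is the only possible involution in the group $G$ of Proposition~\ref{prop:group}. A finite $2$-group with a unique involution is cyclic or generalized quaternion. In particular $G$ is generated by two elements, and so $n\le2$.

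If $n=1$, then $e_2=1$ and $e_1=2$. If $n=2$, then $G$ is not cyclic, and so it has order at least $8$. This says that $(e_1-1)+(e_2-1)\ge3$. Since $e_3=1$ we have $e_2\le2$ and $e_1\le3$, and therefore $(e_1,e_2)=(3,2)$.
\end{proof}

\section{Applications}\label{sec:app}

\subsection{The classification}

We recall the known results on the Brown--Peterson family.
\begin{itemize}
\item Let $p=2$, and let $R$ be a connective $E_{12}$-algebra with a ring map $\pi_0R\to\F_2$. Suppose that $H_*R\to\mathcal A_*$ is injective and has $\xi_1^2$ in its image. Then $\xi_5$ is in the image modulo decomposables \cite[Theorem 1.1.2]{lawson}.
\item For $p$ odd and $4\le n\le\infty$, the $p$-completion of $\BPn n$ is not an $E_{2(p^2+2)}$-algebra \cite[Theorem 1.1]{senger}. A $p$-complete connective spectrum with the same cohomology is equivalent to it \cite{bp,al,lee}.
\end{itemize}
Thus at no prime does a connective $E_\infty$-algebra have the cohomology of $\BPn n$ with $4\le n\le\infty$.

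\begin{thm}\label{thm:classification}
At any prime $p$, a connective $E_\infty$-algebra with nonzero cyclic cohomology has the cohomology of the sphere, of $\BPn n$ with $-1\le n\le3$, or, if $p=2$, of $\ko$ or $\tmf$.
\end{thm}

\begin{proof}
For $p$ odd, this follows from Proposition~\ref{prop:odd} and the results just recalled.

Let $p=2$, and let $(e_i)$ be the profile of $R$. If $e_1=\infty$, then $H_*R=\F_2$. Otherwise the profile reaches zero, by Corollary~\ref{cor:infinite}. If $e_1\le1$, then $H_*R=H_*\BPn n$ for some finite $n$, and $n\le3$ by Lawson's theorem. If $e_1\ge2$, then the last nonzero entry of the profile is $1$ by Proposition~\ref{prop:profile}. Theorem~\ref{thm:finite} now shows that $H_*R$ is
\[
\F_2[\zeta_1^4,\zeta_2^2,\zeta_3,\dots]=H_*\ko\qquad\text{or}\qquad
\F_2[\zeta_1^8,\zeta_2^4,\zeta_3^2,\zeta_4,\dots]=H_*\tmf.\qedhere
\]
\end{proof}

\subsection{Smash factors of Brown--Peterson spectra}

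\begin{cor}\label{cor:wood}
Let $p$ be any prime, $R$ a connective $E_\infty$-algebra, and $X$ a bounded below spectrum. Suppose that $R\wedge X\simeq\BPn n$ with $3\le n\le\infty$. Then either $R$ is the $p$-adic sphere, or $n=3$ and $H^*R\cong H^*\BPn3$.
\end{cor}

\begin{proof}
We have $H^*R\otimes H^*X\cong H^*\BPn n$, and $H^0R\ne0$ because $R$ is a nonzero connective ring. So the lowest cohomology of $X$ is in degree $0$. The projection $H^*X\to H^0X=\F_p$ is $\mathcal A$-linear, and it makes $H^*R$ a quotient of $H^*\BPn n$.

Thus $H^*R$ is cyclic, and its generator is annihilated by the Milnor primitives $Q_j$ for $j\le n$. Among the modules in Theorem~\ref{thm:classification}, $Q_3$ annihilates the generator only for the sphere and $\BPn3$, and $Q_4$ does so only for the sphere. Finally, if $H^*R=\F_p$, then the unit of $R$ is a $p$-adic equivalence.
\end{proof}

\subsection{Smash powers of the Brown--Peterson spectrum}

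\begin{thm}\label{thm:generators}
Let $R$ be a connective $E_\infty$-algebra such that $H_*(R;\F_2)$ is polynomial of finite type on generators of positive even degree. Suppose that $Sq^2$ is nonzero on $H^0R$. Then for every $i\ge2$ there is a generator whose degree lies in the interval $[2^{i+2}-6,\ 2^{i+3}+2]$ and is neither $2^{i+2}-2$ nor $2^{i+3}-2$.

In particular, no smash power of the $2$-primary ring spectrum $BP$ refines to an $E_\infty$-algebra, and neither does $BP^{((G))}$ for any nontrivial cyclic $2$-group $G$.
\end{thm}

\begin{proof}
The algebra $C(R)$ is concentrated in even degrees and contains $\zeta_1^2$. By Proposition~\ref{prop:profile} it is $\F_2[\zeta_1^2,\zeta_2^2,\dots]$. The surjection $H_*R\to C(R)$ preserves Dyer--Lashof operations. By \eqref{eq:DL}, the composite in Theorem~\ref{thm:gap} with $q=1$ therefore sends a lift of $\zeta_i^2$ to a lift of $\zeta_{i+3}^2$, and this is indecomposable. So the hypothesis of that theorem on the range \eqref{eq:range} must fail, which is the first claim.

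The homology of a smash power of $BP$ is polynomial on generators whose degrees have the form $2(2^j-1)$, and $Sq^2$ is nonzero on its unit class. This gives the second claim. The underlying ring spectrum of $BP^{((G))}$ is the $(|G|/2)$-fold smash power of $BP$ \cite{hhr}, which gives the last.
\end{proof}

\end{document}
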